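\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Periodic orbits versus integrability near an invariant torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a real analytic Hamiltonian has analytic action-angle variables near a nondegenerate invariant torus if and only if none of the nearby resonant tori is broken. In particular, smooth or even topological integrability near such a torus implies analytic integrability. The result concerns a single Hamiltonian and needs no convexity.
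\end{abstract}
\maketitle

\section{Introduction}

Let $H$ be a real analytic Hamiltonian with $n\ge2$ degrees of freedom. Let $\cT$ be a \emph{twist torus} of $H$: an invariant Lagrangian torus along which $H$ has a Birkhoff normal form to every order, with nondegenerate quadratic part. (Precise definitions are in Section \ref{sec:prelim}.) The main examples are nondegenerate KAM tori, and those tori of a smoothly integrable system which satisfy Kolmogorov's condition, whatever their frequencies. We compare two classical properties that $H$ may have near $\cT$.

1) \emph{Analytic integrability}. There are real analytic symplectic coordinates $(\theta,I)$ near $\cT=\{I=0\}$ in which $H=h(I)$ and $\det D^2h(0)\ne0$. In other words, the Birkhoff normalization can be made convergent.

2) \emph{Survival of the resonant tori}. The periodic orbits of an integrable system fill $n$-dimensional tori. A perturbation usually destroys such a torus and leaves only a few of its orbits. We call a \emph{broken resonance} a pair of homotopic periodic orbits with the same period and different actions, neither of which lies in an $n$-dimensional family of points with that period. The second property is that some neighborhood of $\cT$ contains no broken resonance.

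The first property clearly implies the second. The question is whether the converse holds, that is, whether the destruction of resonant tori is the only obstruction to integrability. The earlier results known to us are the following.

a) The obstruction was discovered by Poincar\'e \cite{Poincare}. It underlies Siegel's theorem on the divergence of Birkhoff normalizations \cite{Siegel} and many later proofs of nonintegrability, see \cite{Kozlov}.

b) For \emph{families} $H_\eps$ with $H_0$ integrable and nondegenerate, de la Llave \cite{Llave} proved a converse. If Poincar\'e's obstructions vanish to all orders in $\eps$, then the family is integrable, analytically in $\eps$. For the first order problem in the smooth category, see \cite{LMM,Roy}. These results concern the expansion in $\eps$, and they do not apply to one given value of $\eps$.

c) For a single \emph{convex} system, tori of periodic orbits lead to \emph{continuous} invariant foliations. This is known for twist maps of the annulus (see \cite{AMS}), and for Tonelli Hamiltonians without conjugate points \cite{AABZ}. Krikorian \cite[\S1.1]{Krikorian} expects analytic integrability of an analytic twist map when its Mather function is analytic. For planar convex billiards, it was recently shown that a continuous foliation by invariant curves near the boundary forces an analytic collar of caustics \cite{OpenAI}.

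d) Smoothly integrable systems have the second property. So our question contains, for twist tori, a question of Ito \cite{Ito}, who studied it for area preserving maps: does smooth integrability of an analytic system imply analytic integrability? In general the answer is no \cite{BT,GZ}. In those examples the smooth integrals become dependent along a singular set.

In this paper we prove the converse for a single Hamiltonian, in any dimension.

\begin{thm}\label{thm:main}
Let $\cT$ be a twist torus of a real analytic Hamiltonian $H$. The following are equivalent.
\begin{itemize}
\item[(i)] $H$ is analytically integrable near $\cT$.
\item[(ii)] Near $\cT$ there are $n$ first integrals of class $C^2$, not necessarily in involution, whose differentials are independent at every point.
\item[(iii)] On some invariant open neighborhood of $\cT$, the flow commutes with a free continuous action of $\T^n$.
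\item[(iv)] In some neighborhood of $\cT$, every periodic orbit lies in an $n$-dimensional family of points with the same period.
\item[(v)] In some neighborhood of $\cT$, homotopic periodic orbits with the same period have the same action.
\item[(vi)] Some neighborhood of $\cT$ contains no broken resonance.
\end{itemize}
\end{thm}

Thus Ito's question has a positive answer at every Liouville torus satisfying Kolmogorov's condition. An example at the end of the paper shows that this condition cannot be dropped. By (iii) and (v), analytic integrability can be read from the topological dynamics, and also from the marked action spectrum. Here are two more consequences.

\begin{cor}\label{cor:tonelli}
Let $H$ be a real analytic Tonelli Hamiltonian on $T^*\T^n$. Let $\cT$ be a smooth invariant Lagrangian graph on which the flow is smoothly conjugate to a Diophantine linear flow. Then either $H$ is analytically integrable near $\cT$, or every neighborhood of $\cT$ contains a nonempty open set which meets no invariant $C^1$ Lagrangian graph. In particular, these graphs can have full measure near $\cT$ only in the integrable case.
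\end{cor}

\begin{cor}\label{cor:maps}
Let $F$ be a real analytic symplectic diffeomorphism of a surface. Let $\Gamma$ be a smooth invariant circle with Diophantine rotation number and nonzero twist. Then either a neighborhood of $\Gamma$ is analytically foliated by invariant circles, or every neighborhood of $\Gamma$ contains an isolated fixed point of some iterate of $F$.
\end{cor}

Theorem \ref{thm:main} will follow from a quantitative statement, which applies in particular to $h+\eps f$ for each fixed small $\eps$. Put $\T^n=\R^n/2\pi\Z^n$ and
$$E(\delta)=\{(\theta,I)\in(\C^n/2\pi\Z^n)\times\C^n:\ |\Im\theta|<\delta,\ |I|<\delta\}.$$
Let $E_\R(\delta)$ be the set of real points of $E(\delta)$. A holomorphic map is called \emph{real} if it commutes with complex conjugation.

\begin{thm}\label{thm:quant}
For every $n\ge2$ there is an integer $a\ge17$ with the following property. Let $0<\delta\le1/2$ and $H=h(I)+f(\theta,I)$, where $h$ and $f$ are real holomorphic on $E(\delta)$ and
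\begin{equation}\label{eq:small}
|D^2h|\le\delta^{-1},\qquad |D^2h(0)^{-1}|\le\delta^{-1},\qquad |f|\le\delta^a .
\end{equation}
Suppose that $H$ has no broken resonance in $E_\R(\delta)$. Then there is a real analytic symplectic embedding $\Phi:E_\R(\delta^{16})\to E_\R(\delta)$, whose image contains $E_\R(\delta^{17})$, such that $H\circ\Phi=h_\infty(I)$ and $\nabla h_\infty$ is a diffeomorphism onto its image.
\end{thm}

The smallness condition is polynomial in $\delta$. This is why it can be met near any twist torus:

\begin{prop}\label{prop:chart}
Let $\cT$ be a twist torus of $H$ and let $a\ge17$ be an integer. For every small $\delta>0$ there is a real analytic symplectic embedding $\tilde\chi$ of $E_\R(\delta)$ into an $O(\delta)$-neighborhood of $\cT$ such that $\cT\subset\tilde\chi(E_\R(\delta^{17}))$, and $H\circ\tilde\chi$ extends to $E(\delta)$ in the form $h+f$ with the bounds \eqref{eq:small}.
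\end{prop}

The proof of Theorem \ref{thm:quant} is a Newton iteration without small divisors. As in \cite{Llave}, periodic orbits show that each Fourier coefficient of the perturbation is almost divisible by the corresponding divisor. For a single Hamiltonian, however, they give only an inequality, and only at real points, whereas the iteration needs complex domains. Passing from real to complex estimates in the usual way would cost a fixed fraction of the domain at every step. We avoid this loss by measuring the perturbation with a weight which interpolates between the real points and the boundary. Real estimates then propagate along each resonant hyperplane with no loss, and the Ohsawa--Takegoshi theorem carries them off the hyperplane.

Section \ref{sec:prelim} contains the definitions, an estimate for Poincar\'e's periodic orbits, and the proof of Proposition \ref{prop:chart}. In Section \ref{sec:proof} we prove the two theorems and the corollaries, assuming one extension lemma. That lemma is the subject of Section \ref{sec:ext}.

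\section{Preliminaries}\label{sec:prelim}

We write $z\cdot z'=\sum z_jz'_j$, and we use Hermitian norms and the associated operator norms. On $\T^n\times\R^n$ the symplectic form is $\omega_0=d(I\cdot d\theta)$, and Hamilton's equations are $\dot\theta=\partial_IH$, $\dot I=-\partial_\theta H$. The flow of $H$ is denoted by $\varphi^t$.

Let $(\mathcal M^{2n},\omega)$ and $H$ be real analytic. A torus $\cT\subset\mathcal M$ is a \emph{twist torus} if for every $m\ge3$ there are a $C^\infty$ symplectic embedding $\chi$ of a neighborhood of $\T^n\times\{0\}$, with $\chi(\T^n\times\{0\})=\cT$, and a polynomial $h$, such that
\begin{equation}\label{eq:twist}
H\circ\chi=h(I)+O(|I|^m),\qquad \det D^2h(0)\neq0 .
\end{equation}
For a smooth invariant Lagrangian torus with Diophantine linear flow, the first condition holds by Birkhoff's normal form theorem. For a Liouville torus of a smoothly integrable system it holds by the action-angle theorem.

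Let $U$ be an open set on which $\omega=d\lambda$, for instance a tubular neighborhood of $\cT$. A \emph{periodic orbit of period $T$} in $U$ is a solution $\gamma:\R/T\Z\to U$, where $T>0$ need not be the least period. Its \emph{action} is $\int_\gamma(\lambda-H\,dt)$. We say that $\gamma$ \emph{lies in an $n$-dimensional family} if there is a continuous injective map from an open ball of $\R^n$ to the fixed point set of $\varphi^T$ which sends the center to $\gamma(0)$. A \emph{broken resonance in $U$} is a pair of periodic orbits with the same period, homotopic in $U$, with different actions, neither of which lies in an $n$-dimensional family.

The difference of the actions of two homotopic orbits does not depend on $\lambda$. Hence, if $\Phi:U'\to U$ is a symplectic embedding of open sets and $H$ has no broken resonance in $U$, then $H\circ\Phi$ has none in $U'$.

The next lemma is a quantitative form of Poincar\'e's obstruction. The reduction to a function on $\T^n$ used in its proof is classical \cite{Poincare,BL,BK}. We write $f=\sum_{k\in\Z^n} f_k(I)e^{ik\cdot\theta}$.

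\begin{lemma}\label{lem:poincare}
Let $L\ge2$, $T\ge1$ and $0<\eps\le(50L^3T^2)^{-1}$. Let $h(I)$ and $f(\theta,I)$ be real analytic on $U=\T^n\times\{|I-I_*|<1/L\}$, with
$$|D^2h|,\ |D^3h|,\ |D^2h(I_*)^{-1}|\le L,\qquad |Df|,\ |D^2f|\le\eps .$$
Suppose that $\nu=\nabla h(I_*)$ satisfies $T\nu\in2\pi\Z^n$, and that $H=h+f$ has no broken resonance in $U$. Then
$$|f_k(I_*)|\le200L^3T^2\eps^2\qquad\text{whenever } k\ne0,\ k\cdot\nu=0 .$$
\end{lemma}

\begin{proof}
We may assume $I_*=0$. Put $Q=D^2h(0)$. For $\xi\in\R^n$ we look for a solution
$$\theta(t)=\xi+t\nu+\alpha(t),\qquad I(t)=\beta(t),\qquad \alpha(0)=\alpha(T)=0 .$$
The equations are $\dot\alpha=Q\beta+p$, $\dot\beta=q$, where
$$p=\nabla h(\beta)-\nu-Q\beta+\partial_If(\theta,\beta),\qquad q=-\partial_\theta f(\theta,\beta).$$
For given continuous $p,q$ on $[0,T]$, the linear boundary value problem has a unique solution, determined by the relation $\bar\beta=-Q^{-1}\bar p$ between mean values. It satisfies $|\beta-\bar\beta|\le T\|q\|_\infty$ and $\dot\alpha=Q(\beta-\bar\beta)+p-\bar p$. Therefore
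$$\|(\alpha,\beta)\|:=T^{-1}\|\alpha\|_\infty+\|\beta\|_\infty\le2L(\|p\|_\infty+T\|q\|_\infty).$$
The nonlinear problem is thus a fixed point problem for $(\alpha,\beta)$. On the closed ball of radius $R=10LT\eps<1/L$, the map in question has Lipschitz constant at most
$$2L(LR+2T^2\eps)\le24L^3T^2\eps<1/2,$$
and its value at $0$ has norm at most $4LT\eps$. So it has a unique fixed point in this ball, and the fixed point is interior. It is $2\pi\Z^n$-periodic in $\xi$ by uniqueness, and analytic in $\xi$ by the implicit function theorem.

Let $S(\xi)=\int_0^T(I\cdot\dot\theta-H)\,dt$ along this solution. The first variation formula gives $\nabla S(\xi)=I(T)-I(0)$. Hence the solution is $T$-periodic exactly when $\xi$ is a critical point of $S$.

We claim that $S$ is constant. Otherwise its maximum and its minimum give two homotopic orbits of period $T$ with different actions. Let $\gamma$ be one of them. The solution through a fixed point $(\xi,I)$ of $\varphi^T$ close to $\gamma(0)$ lies in the above ball. So $I$ is determined by $\xi$, and $\xi$ is critical for $S$. The critical set of the nonconstant analytic function $S$ has empty interior. By invariance of domain, $\gamma$ lies in no $n$-dimensional family. We have found a broken resonance, and the claim follows.

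Finally, $|\dot\alpha|\le LR+\eps$, and therefore
$$\big|I\cdot\dot\theta-H+h(0)+f(\xi+t\nu,0)\big|\le R(LR+\eps)+\tfrac12LR^2+\eps TR\le2LR^2 .$$
Averaging over $[0,T]$ gives
$$\Big|\frac{S}{T}+h(0)+\sum_{k\cdot\nu=0}f_k(0)e^{ik\cdot\xi}\Big|\le200L^3T^2\eps^2 .$$
The lemma follows by taking Fourier coefficients in $\xi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:chart}]
Take $\chi$ and $h$ as in \eqref{eq:twist}, with $m=a+n+2$. By Grauert's theorem \cite{Grauert} we may regard $\mathcal M$ as an analytic submanifold of some $\R^d$, with an analytic tubular retraction $\pi$. Then $H\circ\pi$ and $\pi^*\omega$ extend holomorphically to a neighborhood of $\cT$ in $\C^d$.

Let $\chi_\delta$ be the Taylor polynomial of $\chi$ in $I$ of degree $m-1$, in which we keep only the Fourier modes with $|k|\le1/\delta$. For these modes $|e^{ik\cdot\theta}|\le e^4$ on $E(4\delta)$. Since the Fourier coefficients of smooth functions decay rapidly, each derivative of $\chi_\delta$ is bounded on $E(4\delta)$ uniformly in $\delta$. For the same reason the $(m-1)$-jets of $\chi_\delta$ and $\chi$ along $\T^n\times\{0\}$ differ by $O(\delta^m)$. Taylor's formula at $(\Re\theta,0)$ now gives, on $E(4\delta)$,
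$$H\circ\pi\circ\chi_\delta-h=O(\delta^m),\qquad \beta:=\chi_\delta^*\pi^*\omega-\omega_0=O(\delta^{m-1}).$$

The closed form $\beta$ has zero periods, because $\omega$ is exact near $\cT$. The radial homotopy in $I$ reduces the search for a primitive of $\beta$ to the same problem for its restriction $\sum_{k\ne0}\beta_ke^{ik\cdot\theta}$ to $I=0$. This restriction has the primitive $\sum_{k\neq0}\beta_k(k,\cdot)e^{ik\cdot\theta}/(i|k|^2)$. Thus $\beta=d\alpha$, with $\alpha$ real holomorphic and
$$\alpha=O(\delta^{m-1-n})=O(\delta^{a+1})\quad\text{on }E(3\delta).$$

Following Moser \cite{Moser}, let $\psi$ be the time-one map of the vector field $Y_t$ defined by $(\omega_0+t\beta)(Y_t,\cdot)=-\alpha$. On $E(\delta)$ we have $\psi=\mathrm{id}+O(\delta^{a+1})$ and $\psi^*(\omega_0+\beta)=\omega_0$. So $\tilde\chi=\pi\circ\chi_\delta\circ\psi$ is symplectic, and $H\circ\tilde\chi=h+O(\delta^{a+1})$ on $E(\delta)$. This gives \eqref{eq:small} for small $\delta$.

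The map $\tilde\chi$ is injective on $E_\R(\delta)$, since $\psi$ is injective and $\chi^{-1}\circ\pi\circ\chi_\delta$ is $C^1$-close to the identity on $E_\R(4\delta)$. Finally, $\chi^{-1}\circ\tilde\chi$ moves points by $O(\delta^{a+1})$. By Brouwer's theorem, the image of $E_\R(\delta^{17})$ under this map contains $\T^n\times\{0\}$.
\end{proof}

\section{Action-angle variables for systems without broken resonances}\label{sec:proof}

We begin with the weight. For $z=x+iy\in\C^n$ and $0\le s<1$ put
$$u(z)=1-\Re(z\cdot z)-3|y|,\qquad \Omega_s=\{z:\ |y|<1,\ u(z)>s\}.$$
On $\Omega_s$ we have $|x|^2+2|y|<1$, so $|z|<1$ and $|y|<1/2$. The function $u$ is $5$-Lipschitz on $\{|x|\le2,\ |y|\le1\}$.

Fix $\delta\in(0,1/2]$ and $\nu_0\in\R^n$, and put
$$\rho=\delta^8,\qquad\kappa=4/3,\qquad \hat u(\theta,z)=u(z)-|\Im\theta|/\delta .$$
Let $N\ge1$ and $\Lambda=N\delta^{-9}$. We say that a Hamiltonian $H=h(I)+f(\theta,I)$ is \emph{of type $(N,s)$} if there is an injective real holomorphic map $\iota:\Omega_s\to\C^n$ with the following three properties.

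a) The function $h$ is real holomorphic on $\iota(\Omega_s)$, and $\nabla h(\iota z)=\nu_0+\rho z$.

b) $|D\iota|\le\Lambda$ and $|(D\iota)^{-1}|\le\Lambda$.

c) The function $f$ is real holomorphic on the \emph{domain}
$$V=\{(\theta,\iota z):\ z\in\Omega_s,\ \hat u(\theta,z)>s\},$$
and $|f(\theta,\iota z)|\le e^{-N(\hat u(\theta,z)-s)}$.

So $z$ is a rescaled frequency, and $f$ is very small in the middle of $V$ but only bounded near its boundary.

\begin{prop}\label{prop:step}
There is $A=A(n)\ge10$ with the following property. Let $H$ be of type $(N,s)$, with no broken resonance in the real part of its domain $V$. Let
\begin{equation}\label{eq:eta}
0<\eta\le1/100,\qquad s+7\eta\le1/2,\qquad N\eta\ge A\log\Lambda .
\end{equation}
Then there is an injective real holomorphic symplectic map $\Psi:V_+\to V$ such that $H\circ\Psi$ is of type $(\kappa N,s+7\eta)$, with a map $\iota_+$ and domain $V_+$.

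Moreover, if $|z|\le1/16$ and $|\Im\theta|\le\delta/20$, then $(\theta,\iota z)\in V_+$ and
\begin{equation}\label{eq:center}
|\iota_+^{-1}(\iota z)-z|\le e^{-N/5},\qquad |\Psi(\theta,\iota z)-(\theta,\iota z)|\le e^{-N/5}.
\end{equation}
\end{prop}

\begin{proof}
We write $X\lesssim Y$ if $X\le\Lambda^CY$, where $C$ depends on $n$ but not on $A$. Since $\Lambda\ge2$, this absorbs constants depending on $n$, as well as fixed powers of $N$ and $1/\delta$. Only finitely many exponents $C$ will occur, and $A$ is chosen large with respect to all of them.

We regard $u$ and $\hat u$ as functions of $I=\iota z$ and $\theta$, and set
$$V_t=\{\hat u>s+t\eta\},\qquad w=e^{-N(u-s)},\qquad W=e^{-N(\hat u-s)},\qquad W_*=e^{-N(\hat u-s-2\eta)}.$$
Then $w\le W\le W_*$. By \eqref{eq:eta}, $W\le\Lambda^{-A}$ on $V_1$ and $W_*\le\Lambda^{-A}$ on $V_3$.

By b), $\iota$ maps any ball $B(z,1/N)\Subset\Omega_s$ onto a set containing $B(\iota z,\Lambda^{-2})$. Also $6/N<\eta$. Hence, for $t\ge0$:

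\smallskip
$(*)$ \emph{The ball of radius $\Lambda^{-2}$ about a point of $V_{t+1}$ lies in $V_t$. On this ball, $\hat u$ differs from its value at the center by at most $6/N$.}
\smallskip

In particular, the weights vary by a bounded factor on such a ball. By Cauchy's inequalities, a bound $\lesssim W$ or $\lesssim W_*$ for a holomorphic function on $V_t$ gives the same bound for its first and second derivatives on $V_{t+1}$. By a), $D^2h\circ\iota=\rho(D\iota)^{-1}$. So $D^2h$, its inverse, and $D^3h$ are $\lesssim1$ on $V_1$.

\emph{Step 1. High modes.} Averaging over real translations of $\theta$ gives
\begin{equation}\label{eq:mode}
|f_ke^{ik\cdot\theta}|\le W\quad\text{on }V_0 .
\end{equation}
For fixed $I$ we have $|f|\le1$ on the strip $|\Im\theta|<\delta(u-s)$. Shifting the contour gives $|f_k|\le e^{-\delta|k|(u-s)}$, and so $|f_ke^{ik\cdot\theta}|\le e^{-\delta|k|(\hat u-s)}$. Put $K=\kappa N/\delta\le\Lambda$. Since $\delta\eta\ge1/\Lambda$, we get on $V_1$
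\begin{equation}\label{eq:tail}
\sum_{|k|>K}|f_ke^{ik\cdot\theta}|\le W^\kappa\sum_{|k|>K}e^{-(|k|-K)/\Lambda}\lesssim W^\kappa .
\end{equation}

\emph{Step 2. Low modes at real resonances.} For $0<|k|\le K$ let
$$P_k=\{z\in\C^n:\ k\cdot(\nu_0+\rho z)=0\}.$$
We claim that
\begin{equation}\label{eq:real}
|f_k(\iota x)|\lesssim w(\iota x)^\kappa\qquad\text{for all real }x\in P_k\cap\Omega_{s+2\eta}.
\end{equation}
Fix such an $x$. Put $w_0=w(\iota x)\le\Lambda^{-A}$ and $T=w_0^{-1/3}$. If $k_i\ne0$, the integer vectors $k_ie_j-k_je_i$ with $j\ne i$ span $k^\perp$ and have length at most $|k|$. So there is $\nu\in k^\perp$ with $T\nu\in2\pi\Z^n$ and $|\nu-\nu_0-\rho x|\le\pi nK/T$.

Write $\nu=\nu_0+\rho x'$. Then $|x'-x|\lesssim w_0^{1/3}$. For large $A$ we have $x'\in\Omega_s$, and $I_*=\iota x'$ satisfies
$$\nabla h(I_*)=\nu,\qquad |I_*-\iota x|\lesssim w_0^{1/3},\qquad |I_*-\iota x|\le\Lambda^{-3}.$$
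By $(*)$, the bounds on $h$ and $f$ required in Lemma \ref{lem:poincare} hold with some $L\lesssim1$ and $\eps\lesssim w_0$. Also $L^3T^2\eps\lesssim w_0^{1/3}$, so $L^3T^2\eps\le1/50$ for large $A$. The lemma gives $|f_k(I_*)|\lesssim T^2w_0^2=w_0^{4/3}$. Since $|f_k(\iota x)-f_k(I_*)|\lesssim w_0\cdot w_0^{1/3}$, the claim follows.

\emph{Step 3. Division.} By \eqref{eq:mode} and \eqref{eq:real}, Lemma \ref{lem:ext} below applies to $\Lambda^{-C}f_k\circ\iota$ on $\Omega_{s+2\eta}$, with $P=P_k$ and $M=\kappa N$. It gives a holomorphic function $r_k$ on $\iota(\Omega_{s+2\eta})$ such that $r_k\circ\iota=f_k\circ\iota$ on $P_k$ and
$$|r_k|\lesssim e^{-\kappa N(u-s-2\eta)}\quad\text{on }\iota(\Omega_{s+3\eta}).$$
We do this for one vector in each pair $\pm k$, and put $r_{-k}(I)=\overline{r_k(\bar I)}$. Because $|k|\le\kappa N/\delta$, we have $|r_ke^{ik\cdot\theta}|\lesssim W_*^\kappa$ on $V_3$. Define
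$$r=\sum_{0<|k|\le K}r_ke^{ik\cdot\theta}+\sum_{|k|>K}f_ke^{ik\cdot\theta},\qquad
g=\sum_{0<|k|\le K}\frac{f_k-r_k}{i\,k\cdot\nabla h}\,e^{ik\cdot\theta}.$$
In the variable $z$, each denominator is an affine function defining $P_k$, and the numerator vanishes on $P_k$. So $r$ and $g$ are real holomorphic on $V_2$, and
\begin{equation}\label{eq:hom}
\nabla h\cdot\partial_\theta g=f-f_0-r .
\end{equation}
Using \eqref{eq:tail}, we have $|r|\lesssim W_*^\kappa$ on $V_3$.

To bound the $k$-th term of $g$ at $(\theta,\iota z)\in V_4$, restrict it to the disk
$$\tau\mapsto\big(\theta,\iota(z+\tau k/|k|)\big),\qquad|\tau|\le1/N .$$
This disk lies in $V_3$, and on it $|(f_k-r_k)e^{ik\cdot\theta}|\lesssim W_*(\theta,\iota z)$. The denominator is affine in $\tau$, with slope of modulus $\rho|k|$. So its modulus is at least $\rho/(2N)$ either at the center or on the whole boundary circle. By the maximum principle, $|g|\lesssim W_*$ on $V_4$.

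\emph{Step 4. The transformation.} On $V_5$ the first derivatives of $g$, $f$, $f_0$ and $r$ are $\lesssim W_*$. Let $\Psi^t$ be the Hamiltonian flow of $g$. For large $A$, a trajectory starting in $V_6$ stays in the ball $(*)$ for $0\le t\le1$. So $\Psi=\Psi^1$ maps $V_6$ injectively into $V_5$, and $|\Psi-\mathrm{id}|\lesssim W_*$.

Put $\{F,g\}=\partial_\theta F\cdot\partial_Ig-\partial_IF\cdot\partial_\theta g$. By \eqref{eq:hom}, $\{h,g\}=f_0+r-f$. Taylor's formula in $t$ then gives $H\circ\Psi=h_++f_+$, where
$$h_+=h+f_0,\qquad f_+=r+\int_0^1\{(1-t)(f_0+r)+tf,\ g\}\circ\Psi^t\,dt .$$
Consequently $|f_+|\lesssim W_*^\kappa$ on $V_6$.

\emph{Step 5. The new frequencies.} We have $\nabla h_+(\iota z)=\nu_0+\rho(z+v(z))$, where $v=\rho^{-1}\nabla f_0\circ\iota$. On $\Omega_{s+\eta}$ we have $|v|,|Dv|\lesssim w$. So for large $A$ we have $|v|\le1/(2N)$ and $|Dv|\le1/4$ there.

Put $s_+=s+7\eta$. For $z\in\Omega_{s_+}$, the contraction principle gives a unique $\sigma(z)$ with
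$$\sigma(z)+v(\sigma(z))=z,\qquad|\sigma(z)-z|\le1/N .$$
The map $\sigma$ is injective, real and holomorphic, and $|D\sigma|,|(D\sigma)^{-1}|\le\kappa$. Hence $\iota_+=\iota\circ\sigma$ satisfies a) and b) for $h_+$ and $\kappa N$.

We have $\hat u(\theta,\sigma(z))>\hat u(\theta,z)-\eta$. Therefore the new domain $V_+$ lies in $V_6$, and on it
$$|f_+(\theta,\iota_+z)|\le\Lambda^Ce^{-4\kappa N\eta}\,e^{-\kappa N(\hat u(\theta,z)-s_+)} .$$
For $A\ge C$ this is c).

Finally, let $|z|\le1/16$ and $|\Im\theta|\le\delta/20$. Then $\hat u(\theta,z)>3/4$, so $w\le W_*\le e^{-N/4}$ at this point. The point $z_+=z+v(z)$ satisfies $\hat u(\theta,z_+)>1/2\geq s_+$ and $\sigma(z_+)=z$. Thus $(\theta,\iota z)=(\theta,\iota_+z_+)\in V_+$. Since $\Lambda^C\le e^{N\eta}\le e^{N/100}$, we obtain \eqref{eq:center}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quant}]
Put $\nu_0=\nabla h(0)$ and $Q=D^2h(0)$. By the Schwarz lemma,
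\begin{equation}\label{eq:schwarz}
|D^2h(I)-Q|\le2\delta^{-2}|I| .
\end{equation}
So for $z\in\Omega_0$ the map $I\mapsto I-Q^{-1}(\nabla h(I)-\nu_0-\rho z)$ is a $\frac12$-contraction of the ball $|I|\le\delta^5$ into its interior. Its fixed point $\iota_0(z)$ satisfies a), with $|D\iota_0|\le2\delta^7$ and $|(D\iota_0)^{-1}|\le\delta^{-9}$. Put $N_0=a\log(1/\delta)$. Then $|f|\le e^{-N_0}$, and since $\hat u\le1$, the Hamiltonian $H$ is of type $(N_0,0)$.

Set
$$N_j=\kappa^jN_0,\qquad \eta_j=\tfrac1{112}\left(\tfrac78\right)^j,\qquad s_0=0,\qquad s_{j+1}=s_j+7\eta_j<\tfrac12 .$$
Then $N_j\eta_j=(7/6)^jN_0/112$. If $a$ is large in terms of $A$, then for all $\delta\le1/2$ and all $j\ge0$,
$$N_j\eta_j\ge A\log(N_j\delta^{-9}),\qquad \sum_{i\ge0}e^{-N_i/5}\le\delta^{20}.$$
The absence of broken resonances is inherited under symplectic embeddings. So Proposition \ref{prop:step} can be applied indefinitely. We obtain maps $\Psi_j$ and $\Phi_j=\Psi_0\circ\dots\circ\Psi_{j-1}$ such that $H\circ\Phi_j=h^{(j)}+f^{(j)}$ is of type $(N_j,s_j)$, with a map $\iota_j$.

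If $|I|<\delta^{14}$, then $I=\iota_0z$ with $|z|=|\nabla h(I)-\nu_0|/\rho\le\delta^5\le1/32$. By induction, \eqref{eq:center} shows that $E(\delta^{14})$ lies in every domain, and that on this set
$$|\iota_j^{-1}-\iota_0^{-1}|\le\delta^{20},\qquad|\Psi_j-\mathrm{id}|\le e^{-N_j/5},\qquad|f^{(j)}|\le e^{-N_j/4}.$$
Hence $|\Phi_j-\mathrm{id}|\le\delta^{20}$ on $E(\delta^{15})$. By Montel's theorem, a subsequence converges there to a real holomorphic symplectic map $\Phi$. The function $H\circ\Phi=h_\infty$ does not depend on $\theta$.

On $E(\delta^{16})$, Cauchy's inequality gives $|D\Phi-\mathrm{Id}|\le\delta^4$. So $\Phi$ embeds $E_\R(\delta^{16})$, and by the contraction principle the image contains $E_\R(\delta^{17})$. Also $|\nabla h_\infty-\nabla h|\le\rho\delta^{20}$ for $|I|<\delta^{15}$. Together with \eqref{eq:schwarz} and Cauchy's inequality, this gives $|Q^{-1}D^2h_\infty-\mathrm{Id}|\le1/2$ for $|I|<\delta^{16}$. Thus $\nabla h_\infty$ is a diffeomorphism of this ball onto its image.
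\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (i) implies (ii) and (iii). It also implies (v). Indeed, where $\nabla h$ is injective, the period and the homotopy class of an orbit determine $I$, and hence the action.

Assume (ii). The Hamiltonian vector fields of the integrals are $C^1$, independent, and commute with that of $H$. Applying their flows one after another to a periodic point, for small times, we get an $n$-dimensional family. Under (iii) such a family is given by the orbit of $\T^n$. So each of (ii) and (iii) implies (iv). Each of (iv) and (v) implies (vi) by definition.

Assume (vi). Proposition \ref{prop:chart} and Theorem \ref{thm:quant}, with $\delta$ small, give analytic action-angle variables on a neighborhood of $\cT$, with $\nabla h_\infty$ a diffeomorphism onto its image. The flow on $\cT$ is smoothly conjugate to a linear flow, so each closed form $d\theta_j$ has the same time average along all its orbits. Thus $\nabla h_\infty(I)$, and hence $I$, is constant on $\cT$. So $\cT$ is one of the tori $I=\mathrm{const}$, and a translation of $I$ gives (i).
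\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tonelli}]
After a symplectic change of variables which is affine on the fibers, $\cT=\{I=0\}$ and $H=c+\nu\cdot I+\frac12Q(\theta)I\cdot I+O(|I|^3)$, with $Q(\theta)$ positive definite. Birkhoff normalization replaces $Q$ by its mean. So $\cT$ is a twist torus.

If $H$ is not analytically integrable near $\cT$, every neighborhood of $\cT$ contains a broken resonance $\gamma_0,\gamma_1$, with period $T$ and actions $S_0<S_1$. These are also the Lagrangian actions. We compare long iterates, as in \cite{AABZ}. Lift both orbits to $\R^n$. Over $[0,mT]$, the lift of $\gamma_1$ has action $mS_1$. A path with the same endpoints which follows the lift of $\gamma_0$ over $[T,(m-1)T]$ can be chosen with action $mS_0+O(1)$. So a finite segment of the lift of $\gamma_1$ is not minimizing, and the same holds for all orbits starting near $\gamma_1(0)$. By Weierstrass's theorem, orbits on an invariant $C^1$ Lagrangian graph lift to minimizers. So no such graph passes near $\gamma_1(0)$.
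\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:maps}]
Let $\mathcal M$ be the product of $\R$, with coordinate $J$, and the mapping torus of $F$, with angle $t$. Equip it with the sum of the area form and $dJ\wedge dt$, and let $H=J+J^2/2$.

By Birkhoff's theorem, in suitable smooth coordinates near $\Gamma$ we have $F=F_0\circ G$. Here $F_0$ is the time-$2\pi$ map of a polynomial $h(I)$ with $h(0)=0$ and $h''(0)\ne0$, and $G=\mathrm{id}+O(I^m)$. Interpolating the generating function of $G$, we see that $F$ is the time-$2\pi$ map of a smooth periodic Hamiltonian $h(I)+O(I^m)$. Its extended phase space gives smooth symplectic coordinates $(\theta,t,I,I')$ near the suspension $\cT\subset\{J=0\}$ of $\Gamma$, in which $J=I'+h(I)+O(I^m)$. The Hessian of $H$ in $(I,I')$ at $0$ has determinant $h''(0)$. So $\cT$ is a twist torus.

If $H$ is analytically integrable near $\cT$, its tori cut out the required foliation on the section $\{t=0,J=0\}$. Otherwise there are periodic orbits arbitrarily close to $\cT$ which lie in no $2$-dimensional family. Such an orbit meets $t=0$ at a fixed point $p$ of some $F^q$. If $p$ were not isolated, the analytic set $\mathrm{Fix}(F^q)$ would contain, by Puiseux's theorem, an injective open arc through $p$. The flow would sweep out a $2$-dimensional family from this arc, a contradiction.
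\end{proof}

\section{Holomorphic extension from resonant hyperplanes}\label{sec:ext}

It remains to prove the lemma used in Step 3. We keep the notation $u$ and $\Omega_s$ of Section \ref{sec:proof}.

\begin{lemma}\label{lem:ext}
Let $P\subset\C^n$ be the complexification of a real affine hyperplane, and let $0\le s<1$ and $M\ge2$. Let $F$ be holomorphic on $\Omega_s$, with $|F|\le1$, and suppose that
\begin{equation}\label{eq:hyp}
|F|\le e^{-M(u-s)}
\end{equation}
at the real points of $P\cap\Omega_s$. Then there is a holomorphic function $R$ on $\Omega_s$ such that $R=F$ on $P\cap\Omega_s$ and
$$|R(z)|\le C_nM^ne^{-M(u(z)-s)}\qquad\text{for }z\in\Omega_s\text{ with }u(z)>s+5/M .$$
The constant $C_n$ depends only on $n$.
\end{lemma}

\begin{proof}
If $P\cap\Omega_s$ is empty we take $R=0$. Otherwise we proceed in two steps.

\emph{Step 1. Inequality \eqref{eq:hyp} holds on all of $P\cap\Omega_s$.} Let $x+iy\in P\cap\Omega_s$ with $y\ne0$. Since $P$ is defined over $\R$, it contains the whole line $\zeta\mapsto x+\zeta y$. Consider the bounded open set
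$$G=\{\zeta\in\C:\ \Im\zeta>0,\ x+\zeta y\in\Omega_s\},$$
which contains $i$. On $G$ we have $|\Im(x+\zeta y)|=|y|\Im\zeta$, so $u(x+\zeta y)$ is harmonic. Hence $\log|F|+M(u-s)$ is subharmonic on $G$.

Let $\zeta$ be a boundary point of $G$. If $x+\zeta y\in\Omega_s$, then $\zeta$ is real, and \eqref{eq:hyp} holds there by hypothesis. Otherwise $u(x+\zeta y)=s$, and we use $|F|\le1$. In both cases the upper limit of the subharmonic function at $\zeta$ is at most $0$. The maximum principle gives \eqref{eq:hyp} at $x+iy$.

\emph{Step 2. Extension.} We use the theorem of Ohsawa and Takegoshi \cite{OT}. Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain, $\psi$ a plurisubharmonic function on $\Omega$, and $P$ a complex hyperplane. The theorem says that a holomorphic function $F$ on $P\cap\Omega$ has a holomorphic extension $R$ to $\Omega$ with
$$\int_\Omega|R|^2e^{-\psi}\le C\int_{P\cap\Omega}|F|^2e^{-\psi},$$
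provided that the right side is finite. The constant $C$ depends only on a bound for the diameter of $\Omega$.

The function $-u=\Re(z\cdot z)+3|\Im z|-1$ is plurisubharmonic. So $\Omega_s$, which is one of its sublevel sets in a convex tube, is pseudoconvex. It is also star-shaped and contained in the unit ball. Take $\psi=-2M(u-s)$. By Step 1 the integrand on the right is at most $1$. Hence $\int_{\Omega_s}|R|^2e^{2M(u-s)}$ is bounded by a constant depending only on $n$.

If $u(z)>s+5/M$, the ball $B(z,1/M)$ lies in $\Omega_s$, and $u\ge u(z)-5/M$ on it. The mean value inequality for $|R|^2$ on this ball gives the required bound.
\end{proof}

\emph{Remark.} The twist condition is needed at the torus $\cT$ itself. On $\T^3\times\R^3$ let
$$H=I_3+I_1I_2^2+\sum_{m\ge1}e^{-m}\cos(m\theta_1+\theta_3),\qquad
g=\sum_{m\ge1}\frac{e^{-m}\sin(m\theta_1+\theta_3)}{1+mI_2^2}.$$
Then $H$ is analytic and $g$ is $C^\infty$. The time-one map of $g$ conjugates $H$ to $h=I_3+I_1I_2^2$. So $H$ has the smooth actions $J=I+\partial_\theta g$, and (ii), (iii), (iv) and (vi) hold near $\cT=\{J=0\}$. The same is true for $H+H^2/2$. Its Hessian in the actions has determinant $-4J_2^2(1+h(J))^2$, so near $\cT$ it satisfies Kolmogorov's condition off a hypersurface.

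Yet there are no analytic action-angle variables near $\cT$. Indeed, the nonresonant tori $J=\mathrm{const}$ are dense, so such variables would define the same fibration. The period integral $J_1$ would then be an affine function of the analytic actions. So the Fourier coefficients of $\partial_{\theta_1}g$ would all be holomorphic in $I_2$ on one disk about $0$. But they have poles at $\pm i/\sqrt m$.

\begin{thebibliography}{99}

\bibitem{AABZ} M. Arcostanzo, M.-C. Arnaud, P. Bolle and M. Zavidovique, \emph{Tonelli Hamiltonians without conjugate points and $C^0$ integrability}, Math. Z. \textbf{280} (2015), 165--194.

\bibitem{AMS} M.-C. Arnaud, J. E. Massetti and A. Sorrentino, \emph{On the fragility of periodic tori for families of symplectic twist maps}, Adv. Math. \textbf{429} (2023); arXiv:2202.00313.

\bibitem{BK} D. Bernstein and A. Katok, \emph{Birkhoff periodic orbits for small perturbations of completely integrable Hamiltonian systems with convex Hamiltonians}, Invent. Math. \textbf{88} (1987), 225--241.

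\bibitem{BL} G. D. Birkhoff and D. C. Lewis, \emph{On the periodic motions near a given periodic motion of a dynamical system}, Ann. Mat. Pura Appl. \textbf{12} (1934), 117--133.

\bibitem{BT} A. V. Bolsinov and I. A. Taimanov, \emph{Integrable geodesic flows with positive topological entropy}, Invent. Math. \textbf{140} (2000), 639--650.

\bibitem{GZ} G. Gorni and G. Zampieri, \emph{Analytic-non-integrability of an integrable analytic Hamiltonian system}, Differential Geom. Appl. \textbf{22} (2005), 287--296.

\bibitem{Grauert} H. Grauert, \emph{On Levi's problem and the imbedding of real-analytic manifolds}, Ann. of Math. \textbf{68} (1958), 460--472.

\bibitem{Ito} H. Ito, \emph{Does smooth integrability of analytic systems imply their analytic integrability?} (in Japanese), RIMS K\^oky\^uroku \textbf{938} (1996).

\bibitem{Kozlov} V. V. Kozlov, \emph{Integrability and non-integrability in Hamiltonian mechanics}, Russian Math. Surveys \textbf{38} (1983), no.~1, 1--76.

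\bibitem{Krikorian} R. Krikorian, \emph{On the divergence of Birkhoff normal forms}, Publ. Math. IH\'ES \textbf{135} (2022), 1--181; arXiv:1906.01096.

\bibitem{Llave} R. de la Llave, \emph{On necessary and sufficient conditions for uniform integrability of families of Hamiltonian systems}, International Conference on Dynamical Systems (Montevideo, 1995), Pitman Res. Notes Math. Ser. 362, 1996; mp\_arc 95-457.

\bibitem{LMM} R. de la Llave, J. M. Marco and R. Moriy\'on, \emph{Canonical perturbation theory of Anosov systems and regularity results for the Liv\v sic cohomology equation}, Ann. of Math. \textbf{123} (1986), 537--611.

\bibitem{Moser} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. \textbf{120} (1965), 286--294.

\bibitem{OT} T. Ohsawa and K. Takegoshi, \emph{On the extension of $L^2$ holomorphic functions}, Math. Z. \textbf{195} (1987), 197--204.

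\bibitem{OpenAI} OpenAI, \emph{Continuous phase foliations create analytic caustic collars}, preprint, September 2026, github.com/openai/math.

\bibitem{Poincare} H. Poincar\'e, \emph{Les m\'ethodes nouvelles de la m\'ecanique c\'eleste}, vol.~I, Gauthier-Villars, Paris, 1892, Chapters III--V.

\bibitem{Roy} N. Roy, \emph{Regular deformations of completely integrable systems}, arXiv:math/0504379.

\bibitem{Siegel} C. L. Siegel, \emph{\"Uber die Existenz einer Normalform analytischer Hamiltonscher Differentialgleichungen in der N\"ahe einer Gleichgewichtsl\"osung}, Math. Ann. \textbf{128} (1954), 144--170.

\end{thebibliography}

\end{document}
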